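\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\dd}{\mathsf d}
\newcommand{\area}{\operatorname{area}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Flux}{\operatorname{Flux}}
\newcommand{\Res}{\operatorname{Res}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title{Helicoidal minimal surfaces of prescribed genus and twist}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\em Abstract: For every $g\geq1$ and every twist angle greater than $\pi$, we construct a properly embedded minimal surface in $\R^3$ that is invariant under the screw motion with that angle, is asymptotic to the helicoid, and has $g$ handles per period. These surfaces satisfy a compactness theorem with no loss of genus. In particular, they converge subsequentially to genus-$g$ helicoids as the angle tends to infinity.}

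\section{Introduction}

Write $X,Y,Z$ for the coordinate axes of $\R^3$, and $\sigma_t$ for rotation by $t$ about $Z$ followed by vertical translation by $t$. The standard helicoid is $H=\bigcup_t\sigma_tX$. Our main result is

\begin{theorem}\label{thm1}
Let $g\geq1$ and $\pi/2<h\leq\infty$. There is a connected, complete, properly embedded minimal surface $M\subset\R^3$, containing $X\cup Z$, with the following properties.
\begin{enumerate}
\item If $h<\infty$, then $\sigma_tM=M$ exactly when $t\in2h\Z$, and $M\cap\{z=h\}$ is a line. The quotient $M/\sigma_{2h}$ has genus $g$ and two ends, and is asymptotic to $H/\sigma_{2h}$.
\item If $h=\infty$, then $M$ has genus $g$ and is asymptotic to $H$.
\end{enumerate}
\end{theorem}

Here one surface is \emph{asymptotic} to another if, after compact subsets are removed from both, it is the normal graph of a function that tends to zero at infinity together with its gradient.

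The case $h=\infty$ is the main theorem of Hoffman, Traizet and White \cite{II,Acta}. The case $h=\pi$ gives, in every genus, a translation-invariant helicoid with handles that makes one full turn per period. The range of $h$ is sharp. Indeed, Hoffman and White \cite[Section 3]{HW2} proved that for $h\leq\pi/2$, the only properly immersed, $\sigma_{2h}$-invariant minimal surface that is asymptotic to $H$ and has a line as a horizontal slice is $H$ itself.

\medskip

Let $\Sp^2(R)$ be the sphere of radius $R$, with $\Sp^2(\infty)=\R^2$. In Definition \ref{def} we introduce \emph{admissible surfaces of type $(g,h,R)$} in $\Sp^2(R)\times\R$. For $R=\infty$ they are surfaces as in Theorem \ref{thm1} that meet $H$ only along straight lines and have their handles lined up along $Y$ and its images. For finite $R$ and $h$ they exist by \cite{I,Acta}. Theorem \ref{thm1} is a consequence of the following compactness theorem.

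\begin{theorem}\label{thm2}
Let $M_n$ be admissible of type $(g,h_n,R_n)$, where $h_n\to h\in(\pi/2,\infty]$ and $R_n\to\infty$. The values $R_n=\infty$ and $h_n=\infty$ are allowed. Then a subsequence converges, smoothly on compact sets and with multiplicity one, to an admissible surface of type $(g,h,\infty)$.
\end{theorem}

Thus for each $\eta>\pi/2$, the admissible surfaces in $\R^3$ of genus $g$ with $\eta\leq h\leq\infty$ form a compact set. We make no claim about uniqueness, or about continuous dependence on $h$.

\subsection{Earlier work}
For $g=1$, Theorem \ref{thm1} is due to Hoffman, Karcher and Wei \cite{HKW} when $h=\pi$, and to Weber, Hoffman and Wolf \cite{WHW} in general. Hoffman and White \cite{HW1} gave a variational proof and proved compactness in genus one. Traizet and Weber \cite{TW}, and later Freese \cite{F}, constructed screw-motion invariant examples of higher genus. Their method perturbs a degenerate limit, so it reaches only small intervals of twist angles. The general compactness theory of Bernstein and Breiner \cite{BB2} does not exclude loss of genus when $g\geq2$.

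The closest work is \cite{I,II,Acta}. Periodic examples in $\Sp^2\times\R$ are constructed there, but for general $g$ the genus of the limit in $\R^3$ is determined only when $h=\infty$. From \cite{II} we take the plan of computing the horizontal force on escaping handles, the logarithmic barriers, and the observation that the cross term in the force is negligible because a residue is real. Our area estimate is a variant of one in \cite{I}, and counting tangencies to bound curvature is an idea of \cite{HW1}.

We add three things. The first is a description of the surfaces away from the handles that is uniform in $h$ and $R$. The second is a lower bound for the flux of a cluster of handles that needs no information on their shape. The third is a calibration argument for handles near the equator, which replaces the blow-up analysis and Alexandrov reflection of \cite{II}.

\section{Preliminaries}

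\subsection{Symmetries}
In polar coordinates about a point $O$, the metric of $\Sp^2(R)\times\R$ is
$$dr^2+\lambda^2d\theta^2+dz^2,\qquad \lambda=R\sin(r/R)\quad(\lambda=r\text{ if }R=\infty).$$
Let $Z$ and $Z^*$ be the vertical lines through $O$ and its antipode $O^*$. Let $X^+$, $Y^+$, $X^-$ be the meridians $\theta=0,\pi/2,\pi$ at height $0$, and $X$, $Y$ the geodesics containing them. Define $\sigma_t$ and $H$ as in $\R^3$. We write $\rho_\gamma$ for the half-turn about a horizontal or vertical geodesic $\gamma$, $E$ for the equator $r=\pi R/2$, and $\mu_E$ for the reflection in $E\times\R$. Objects that do not exist when $R=\infty$ or $h=\infty$ are to be ignored, and $M/\sigma_{2h}$ means $M$ when $h=\infty$.

Let $B=\{0<r<\pi R,\ \theta\in\R\}$ be the universal cover of $\Sp^2(R)\setminus\{O,O^*\}$. The component of the complement of $H$ that contains $Y^+$ is identified with
$$H^+=\{0<\theta-z<\pi\}\subset B\times\R.$$
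On it, $\rho_Y$ acts by $(\theta,z)\mapsto(\pi-\theta,-z)$. Put $\Gamma^+=\sigma_hX^+$ and $\Gamma^-=\rho_Y\Gamma^+$. The meridians $X^+,\Gamma^+,X^-,\Gamma^-$ lie in $\partial H^+$, at
\begin{equation}\label{edges}
(\theta,z)=(0,0),\quad(h,h),\quad(\pi,0),\quad(\pi-h,-h).
\end{equation}

On $B$ we use the conformal coordinate $\zeta=s+i\theta$, where $ds=dr/\lambda$. The metric is then $\lambda^2|d\zeta|^2$. The symbols $D$ and $\Delta$ denote the euclidean gradient and Laplacian in $\zeta$. Note that $|D\log\lambda|\leq1$.

\subsection{Admissible surfaces}

\begin{definition}\label{def}
Let $g\geq1$, $\pi/2<h\leq\infty$ and $0<R\leq\infty$, with $h<\infty$ if $R<\infty$. Let $M\subset\Sp^2(R)\times\R$ be a connected, properly embedded minimal surface without boundary, and let
$$S=M\cap H^+\cap\{|z|<h\}.$$
We call $M$ \emph{admissible of type $(g,h,R)$} if the following hold.
\begin{enumerate}
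\item[(A1)] $M\cap H=Z\cup Z^*\cup\bigcup_{j\in\Z}\sigma_{jh}X$ and $M\cap\{z=h\}=\sigma_hX$. For $h=\infty$ this means $M\cap H=Z\cup X$.
\item[(A2)] $S$ meets $Y$ orthogonally in a finite set $P$, exactly $g$ points of which satisfy $r<\pi R/2$, and $S/\rho_Y$ is an open disk.
\item[(A3)] If $R<\infty$, then $M$ is $\mu_E$-invariant, and $S\cap(E\times\R)$ consists of an arc from $X^+$ to $\Gamma^+$ and its image under $\rho_Y$. If $R=\infty$, then $M/\sigma_{2h}$ is asymptotic to $H/\sigma_{2h}$, and for large $t$ the slice $S\cap\{r=t\}$ consists of a graph over $0<\theta<h$ and its image under $\rho_Y$.
\end{enumerate}
\end{definition}

By Schwarz reflection, $M$ is invariant under the half-turns about the geodesics in (A1), hence under $\rho_Y$ and $\sigma_{2h}$. These geodesics cut $M$ into congruent copies of $S$. The edges of $S$ are the four meridians \eqref{edges}, the segments $Z^\pm=Z\cap\{0<\pm z<h\}$, and the corresponding segments of $Z^*$. We write $\overline S$ for the union of $S$ and its horizontal edges. It is a properly embedded surface with boundary in $B\times\R$.

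\begin{proposition}\label{topology}
An admissible surface of type $(g,h,\infty)$ has the properties listed in Theorem \ref{thm1}. If $R<\infty$, then $M/\sigma_{2h}$ has Euler characteristic $-4g$.
\end{proposition}

\begin{proof}
By (A2), $S$ is connected and has Euler characteristic $2-\#P$. If $h<\infty$, the components of $M\cap H^+$ are the surfaces $\sigma_{2jh}S$. A screw motion $\sigma_t$ preserving $M$ permutes them, so $t\in2h\Z$. The quotient $M/\sigma_{2h}$ is orientable, since $\sigma_{2h}$ is a product of two Schwarz reflections.

The quotient consists of two copies of $S$ and some vertices and edges. The numbers of vertices and edges are $(4,8)$ if $R<\infty$, $(2,6)$ if $h<R=\infty$, and $(1,4)$ if $h=R=\infty$. The Euler characteristics are therefore $-4g$, $-2g$ and $1-2g$. In the last two cases there are two ends and one end respectively, so the genus is $g$.
\end{proof}

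We use the following existence theorem: see \cite[Theorems 1 and 6.1]{I}, or \cite[Theorem 2 and Section 5]{Acta}.

\begin{theorem}[Hoffman, Traizet, White]\label{HTW}
Let $R$ and $h$ be finite, let $g\geq1$, and choose a sign $\pm$. There is an embedded minimal surface $S\subset H^+\cap\{|z|<h\}$, bounded by $X$, $\Gamma^+$, $\Gamma^-$ and the parts of $Z$, $Z^*$ with $|z|\leq h$, such that:
\begin{itemize}
\item $S$ is invariant under $\rho_Y$ and $\mu_E$, and $S\cap Y$ has $2g$ points;
\item $\rho_Y$ preserves the orientation of $S$ and acts as $-1$ on $H_1(S,\Z)$;
\item the closure of $S\cup\rho_ZS$ is a smooth embedded surface with boundary $H\cap\{|z|=h\}$;
\item $X^\pm$ and $Z^+$ are the two edges of a corner of $S$ at $O$.
\end{itemize}
\end{theorem}

\begin{proposition}\label{exist}
If $h>\pi/2$ and the sign is $(-1)^g$, the surface $M$ generated from this $S$ by Schwarz reflection is admissible of type $(g,h,R)$.
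\end{proposition}

\begin{proof}
Each component of $S$ has an edge, and each edge is linked through corners to $Z^+$ or to $Z^-=\rho_YZ^+$. So $M$ and $S/\rho_Y$ are connected. The condition on homology then says that $S/\rho_Y$ is a disk \cite[Proposition 5.2]{I}. Thus (A1) and (A2) hold.

By symmetry and embeddedness, $S$ meets $E\times\R$ orthogonally, so no point of $P$ lies on $E$. The map $\mu_E$ induces an orientation-reversing involution of the disk $S/\rho_Y$, and the fixed set of such an involution is one arc. Hence $S\cap(E\times\R)$ consists of two arcs exchanged by $\rho_Y$. The one that starts on $X^+$ ends on $\Gamma^+$ or on $\Gamma^-$.

The surface $S\cap\{r<\pi R/2\}$ is a double cover of a disk with $g$ branch points. It has two boundary curves if $g$ is even and one if $g$ is odd. If $g$ is even, its boundary contains the path formed by $X^+,Z^+,\Gamma^+$, and an equatorial arc must close this path. If $g$ is odd, it contains the path $X^+,Z^-,\Gamma^-$, which must not be closed by an equatorial arc. In both cases the arc from $X^+$ ends on $\Gamma^+$.
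\end{proof}

Theorem \ref{thm1} follows from Propositions \ref{topology} and \ref{exist} and Theorem \ref{thm2}, applied with finite $R_n\to\infty$ and finite $h_n\to h$.

\subsection{Setup}
Fix $g$ and $\eta>\pi/2$. From now on all surfaces are admissible with this $g$ and with $h\geq\eta$, and constants may depend on $g$ and $\eta$. Regard $P$ as a subset of the line $\theta=\pi/2$ in $B$. Define on $B$, and hence on $B\times\R$,
$$\dd=\min\{\lambda,\dist_B(\cdot,P)\},\qquad\delta=\dd/\lambda.$$
The function $\dd$ is $1$-Lipschitz and $\rho_Y$-invariant, and $\dd\leq R$. The function $\delta$ is comparable to the minimum of $1$ and the euclidean distance from $\zeta$ to $P$.

\begin{proposition}\label{sheets}
There are constants $\Lambda$ and $C$ such that $\overline S\cap\{\dd\geq\Lambda\}$ is the disjoint union of a graph
$$z=f=\theta-u\qquad\text{over }\{\dd\geq\Lambda,\ 0\leq\theta\leq h\},$$
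called the upper sheet, and its image under $\rho_Y$. The graph has slope at most $1$. Moreover $0\leq u\leq\pi$, $u=0$ for $\theta\in\{0,h\}$, and
\begin{equation}\label{schauder}
|Du|\leq C\delta^{-1},\qquad|\Delta u|\leq C\lambda^{-2}\delta^{-4}.
\end{equation}
\end{proposition}

This is proved in Appendix \ref{app-sheets}. The main step toward Theorem \ref{thm2} is

\begin{theorem}\label{bound}
There is a constant $r_0=r_0(g,\eta)$ such that every point of $P$ lies within distance $r_0$ of $O$ or $O^*$.
\end{theorem}

Suppose that this fails along a sequence $M_n$ of type $(g,h_n,R_n)$. Order the $g$ points of $P_n\cap\{r<\pi R_n/2\}$ by increasing $r$. Along a subsequence, $r$ either stays bounded or tends to infinity at each of them. We call the points of the second kind, and their images under $\mu_E$, the \emph{escaping points}.

Let $L_n\to\infty$ be the value of $\lambda$ at the first escaping point. Normalize $s$ so that this point is
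$$p=i\pi/2.$$
Let $b_n\in(0,\infty]$ be the value of $s$ on the equator, with $b_n=\infty$ if $R_n=\infty$, and put $\tau_n=\tanh b_n$. Then
\begin{equation}\label{lambda}
\lambda=\frac{L_n}{\cosh s-\tau_n\sinh s},\qquad \tfrac12L_ne^s\leq\lambda\leq2L_ne^s\quad\text{for }s\leq b_n.
\end{equation}
We may assume that $h_n\to h_\infty\in[\eta,\infty]$, that $b_n\to b_\infty\in[0,\infty]$, and that each escaping point converges in the $\zeta$-plane or tends to infinity. Let $Q$ be the set of finite limits. It contains $p$ and lies on the ray $s\geq0$, $\theta=\pi/2$. There are two cases:
\begin{itemize}
\item Case 1: $b_\infty>0$.
\item Case 2: $b_\infty=0$.
\end{itemize}
We shall show that neither occurs.

\subsection{The forces behind the proof of Theorem \ref{bound}}
The following picture is only a guide. The two sheets are joined by a cluster of small necks near each point of $Q$. By symmetry, the force on each cluster in the direction of $Y$ is zero. In Case 1, the cluster at $p$ is repelled by the axis and attracted by the other clusters. Both effects push it outward, whatever the value of $h_\infty$. In Case 2 there is one cluster, at the equator, and it is balanced as a whole. But (A3) says that the equator passes between the necks and not through one of them. The two halves of the cluster then attract each other, and nothing holds them apart.

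\subsection{The domain $\Omega_n$ and the function $u_n$}
Put $T_n=\frac12\log L_n$ and $\varepsilon_n=L_n^{-1/4}$. Let $\Omega_n$ be the rectangle
$$-T_n\leq s\leq2b_n+T_n,\qquad0\leq\theta\leq h_n,$$
minus the open euclidean disks of radius $\varepsilon_n$ about the escaping points. By \eqref{lambda}, the other points of $P_n$ are at distance at least $T_n-O(1)$ from the rectangle. Consider the half $s\leq b_n$ of $\Omega_n$. Where $s\leq-1$ we have $\lambda\geq\frac12L_n^{1/2}$ and $\delta\geq1/C$. Where $s\geq-1$ we have $\lambda\geq\frac12L_ne^s$ and $\delta\geq\varepsilon_n/C$. So for large $n$ the function $u_n$ of Proposition \ref{sheets} is defined on $\Omega_n$, is symmetric about $s=b_n$, and satisfies
\begin{equation}\label{est}
|Du_n|\leq\frac C{\varepsilon_n},\qquad|\Delta u_n|\leq\frac{C_1}{L_n}\min\{1,e^{-2s}\}\qquad(s\leq b_n).
\end{equation}

Let $\chi_n$ be the vector field with components $(\Re k_n,\Im k_n)$ in the coordinates $(s,\theta)$, where
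$$k_n(\zeta)=\cosh(\zeta-p)-\tau_n\sinh(\zeta-p).$$
It is conformal, and $\Div(\lambda^2\chi_n)=0$ by \eqref{lambda}, so it is a Killing field. It is $\rho_Y$-invariant because $k_n$ is real on $\theta=\pi/2$. Define
$$\omega_n=2\Re(u_{n,\zeta}\,k_n\,d\zeta).$$
Let $\gamma$ be a circular arc in a fixed compact subset of $\{0<\theta<h_\infty\}\setminus Q$, with right-hand euclidean unit normal $\nu$. We have $f_{n,\zeta}^2=-\frac14+iu_{n,\zeta}+u_{n,\zeta}^2$. By \eqref{schauder} and Proposition \ref{fluxformula}, the flux of $\chi_n$ across the curve over $\gamma$ in the upper sheet is
\begin{equation}\label{flux}
\begin{split}
\Flux(\gamma)={}&\int_\gamma\lambda^2\chi_n\cdot\nu\,|d\zeta|+\frac12\Im\int_\gamma k_n\,d\zeta\\
&-\int_\gamma\omega_n-2\Im\int_\gamma u_{n,\zeta}^2\,k_n\,d\zeta+O(L_n^{-2}).
\end{split}
\end{equation}

\subsection{Organization of the paper}
Sections \ref{case1} and \ref{case2} treat the two cases. Each states the estimates it needs, derives the contradiction, and then proves the estimates. Section \ref{limit} deduces Theorem \ref{thm2}. The Appendix, which is independent of these three sections, proves Proposition \ref{sheets} and the area and flux formulas.

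\section{Case 1: $b_\infty>0$}\label{case1}

For $q=s_q+i\pi/2$, let $G_q$ be the positive Green function of the strip $0<\theta<h_\infty$ with pole $q$. With $\kappa=\pi/h_\infty$,
$$G_q=\frac12\log\frac{\cosh\kappa(s-s_q)-\cos\kappa(\theta+\pi/2)}{\cosh\kappa(s-s_q)-\cos\kappa(\theta-\pi/2)}.$$
If $h_\infty=\infty$, this is to be read as $G_q^\infty=\log|\zeta-\overline q|-\log|\zeta-q|$. In both cases $G_q$ is even in $s-s_q$ and decreases as $|s-s_q|$ increases.

The next two propositions hold in Case 2 as well.

\begin{proposition}\label{harmonic}
Along a subsequence, $(\log L_n)u_n$ converges in $C^1$ on compact subsets of $\{0<\theta<h_\infty\}\setminus Q$ to a function
$$v=c_0\theta+\sum_{q\in Q}c_qG_q,\qquad c_q\geq0.$$
\end{proposition}

\begin{proposition}\label{positive}
The coefficient $c_p$ is positive.
\end{proposition}

Fix $0<a<\min\{1/2,\eta-\pi/2\}$ so small that the disk $U=\{|\zeta-p|\leq a\}$ contains no other point of $Q$. Error terms as $n\to\infty$ may depend on $a$.

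\begin{proposition}\label{cross}
We have $\int_{\partial U}\omega_n=O(\varepsilon_n)$.
\end{proposition}

Granting these three statements, we obtain

\begin{proposition}
Case 1 does not occur.
\end{proposition}

\begin{proof}
The part of $S_n$ over $U$ is compact, and its boundary consists of two curves exchanged by $\rho_Y$. The fluxes of $\chi_n$ across them are equal and have sum zero. So $\Flux(\partial U)=0$. The first two integrals in \eqref{flux} vanish on $\partial U$. Multiplying by $(\log L_n)^2$ and using Propositions \ref{harmonic} and \ref{cross}, we get
$$0=\Im\int_{\partial U}v_\zeta^2\,k\,d\zeta=2\pi\Re\Res_p(v_\zeta^2k),$$
where $k=\lim k_n$. We have $k(p)=1$ and $k'(p)=-\tanh b_\infty$.

Near $p$ write $v=-c_p\log|\zeta-p|+w$, with $w$ harmonic. The residue is $\frac14c_p^2k'(p)-c_pw_\zeta(p)$. The terms $c_0\theta$ and $c_p(G_p+\log|\zeta-p|)$ of $w$ are even in $s$. Hence
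$$0=-\Re\Res_p(v_\zeta^2k)=\frac{c_p^2}4\tanh b_\infty+\frac{c_p}2\sum_{q\neq p}c_q\,\partial_sG_q(p).$$
The first term is positive by Proposition \ref{positive}. The others are nonnegative because $s_q>0$. This is a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{harmonic}}
In the rest of this section we drop the index $n$ where possible. Define $\psi(s)$ for $-T\leq s\leq b$ by
$$\psi''=-C_1L^{-1}\min\{1,e^{-2s}\},\qquad\psi(-T)=0,\qquad\psi'(b)=0,$$
and extend it symmetrically about $s=b$. Then $0\leq\psi\leq C_1L^{-1}(T+1)^2$. By \eqref{est}, $u-\psi$ is subharmonic in $\Omega$. We claim that in $\Omega$
\begin{equation}\label{barrier}
u-\psi\leq\frac{4\pi}{\log L}\sum_qG^\infty_q+2\arctan\frac\theta{s+T}+2\arctan\frac\theta{2b+T-s}.
\end{equation}
The sum is over the escaping points, and the last term is omitted if $b=\infty$.

Each term on the right is harmonic and nonnegative. The right side is at least $\pi$ on the sides $s=-T$ and $s=2b+T$. The same is true on the small circles, since $G_q^\infty\geq\log(1/\varepsilon)=\frac14\log L$ on the circle about $q$. On the rest of the boundary, $u=0$. As $u-\psi$ is bounded above, the maximum principle needs no condition at the corners or at infinity. This proves \eqref{barrier}.

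Since $\log L=2T$, it follows that $(\log L)u$ is locally uniformly bounded away from $Q$. Its Laplacian tends to zero by \eqref{est}. Both facts remain true after odd reflection across $\theta=0$ and $\theta=h_n$. So a subsequence converges locally in $C^1$ to a harmonic function $v\geq0$ that vanishes on the boundary of the strip. By \eqref{barrier}, $v\leq C+8\theta$ outside a neighborhood of $Q$.

By B\^ocher's theorem there are $c_q\geq0$ such that $v-\sum c_qG_q$ is harmonic in the whole strip. This function vanishes on the boundary and is $O(1+\theta)$. By reflection and Liouville's theorem, it is zero if $h_\infty<\infty$ and a multiple of $\theta$ if $h_\infty=\infty$. \qed

\subsection{Proof of Proposition \ref{positive}}
Let $\Sigma$ be the part of $S$ over $U$. Since $u\to0$ on $\partial U$ and $a<1/2$, the upper boundary curve of $\Sigma$ lies in $\{z>1\}$ for large $n$. The lower one lies in $\{z<-1\}$. As $z$ is harmonic on $\Sigma$, the number
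$$F=\int_{\Sigma\cap\{z=t\}}|\nabla z|$$
does not depend on $t\in(-1,1)$, and equals the vertical flux across the upper curve. It is positive, because $\Sigma$ contains a point of $P$, which has height $0$ and a vertical tangent plane. By Proposition \ref{fluxformula},
$$F=-\int_{\partial U}Du\cdot\nu\,|d\zeta|+O(L^{-2}),\qquad\text{so}\qquad F\log L\to2\pi c_p.$$

Proposition \ref{area} gives $\area\Sigma\leq Ca^2L^2\leq Ca^2R^2$ for large $n$, with $C$ independent of $a$. View $\Sigma$ as a surface in $\R^4\supset\Sp^2(R)\times\R$. Its mean curvature is at most $2/R$. The Michael--Simon inequality \cite{MS} gives, for every domain $\Sigma'\subset\Sigma$,
$$(\area\Sigma')^{1/2}\leq C\operatorname{length}(\partial\Sigma')+CR^{-1}\area\Sigma'.$$
We may take $a$ so small that the last term is absorbed by the left side.

For $0<t\leq1$, let $A(t)$ be the area of $\Sigma\cap\{|z|<t\}$ and $\ell(t)$ the length of its boundary. By the coarea formula and the Cauchy--Schwarz inequality, for almost every $t$,
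$$A'(t)\geq\frac{\ell(t)^2}{2F}\geq\frac{4c}FA(t),$$
where $c>0$ is a constant. Also $A(1/2)\geq\int_{|z|<1/2}|\nabla z|^2=F$. Integrating from $1/2$ to $1$,
$$CL^2\geq A(1)\geq Fe^{2c/F}\geq c\,e^{c/F}.$$
Thus $\liminf F\log L\geq c/2$, and $c_p>0$. \qed

\subsection{Proof of Proposition \ref{cross}}\label{sec-cross}
Let $N$ be the union of the disks of radius $\varepsilon$ about the escaping points that tend to $p$. Since $k_n$ is holomorphic, $|d\omega|\leq C|\Delta u|\leq C/L$ on $U\setminus N$. By Stokes' theorem,
$$\int_{\partial U}\omega=\int_{\partial N}\omega+O(L^{-1}).$$
Let $\beta$ be the boundary of a component of $N$, and $q$ an escaping point in that component. The length and diameter of $\beta$ are $O(\varepsilon)$. On $\beta$ we have $k_n=k_n(q)+O(\varepsilon)$ and $|Du|\leq C/\varepsilon$. Because $k_n(q)$ is real,
$$\int_\beta\omega=k_n(q)\int_\beta du+O(\varepsilon)=O(\varepsilon).$$
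There are at most $2g$ components, so the proposition follows. \qed

\section{Case 2: $b_\infty=0$}\label{case2}

Now $R_n=L_n\cosh b_n$ is finite, $R_n/L_n\to1$, and $Q=\{p\}$. Let $o_n=b_n+i\pi/2$ be the point $E\cap Y^+$, so that $o_n\to p$. Put $\phi=\theta-\pi/2$. We multiply $k_n$, $\chi_n$ and $\omega_n$ by $\cosh b_n$. Formula \eqref{flux} still holds, now with
$$k_n=\cosh(\zeta-o_n).$$
On the equator, $k_n=\cos\phi$ and $\lambda=R_n$.

Consider the half-disk $U_n=\{|\zeta-o_n|\leq a,\ s\leq b_n\}$. Let $\gamma_n$ be its semicircle, oriented from $o_n+ia$ to $o_n-ia$. By (A3) and Proposition \ref{sheets}, the equatorial arc from $X^+$ to $\Gamma^+$ follows the upper sheet until $\phi=-\varepsilon_n$. It then stays in $\{|\phi|\leq\varepsilon_n\}$, since the remaining points of the slice belong to the other arc. Finally it follows the upper sheet from $\phi=\varepsilon_n$ on. Let $\alpha_n$ be the portion of this arc from $\phi=-a$ to $\phi=a$. On all of $\alpha_n$ we define $u_n=\theta-z\in[0,\pi]$.

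\begin{proposition}\label{calibration}
We have $\int_{\alpha_n}|d\phi|=O(1)$, and
$$-2\Im\int_{\gamma_n}u_{n,\zeta}^2\,k_n\,d\zeta\leq J_n+O(L_n^{-2}),\qquad J_n:=\int_{\gamma_n}\omega_n+\int_{\alpha_n}\cos\phi\,du_n.$$
\end{proposition}

\begin{proposition}\label{cross2}
We have $J_n=O(\varepsilon_n)$.
\end{proposition}

Together they give

\begin{proposition}
Case 2 does not occur.
\end{proposition}

\begin{proof}
Multiply the inequality by $(\log L_n)^2$ and let $n\to\infty$. With $\gamma=\lim\gamma_n$, we get
$$-2\Im\int_\gamma v_\zeta^2\cosh(\zeta-p)\,d\zeta\leq0$$
for every small $a$. The integrand is $\frac14c_p^2(\zeta-p)^{-2}+O(|\zeta-p|^{-1})$, and $\int_\gamma(\zeta-p)^{-2}d\zeta=-2i/a$. So the left side is $c_p^2/a+O(1)$ as $a\to0$. This contradicts Proposition \ref{positive}.
\end{proof}

Theorem \ref{bound} will thus be established once the two propositions are proved.

\subsection{Proof of Proposition \ref{calibration}}
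We again drop the index $n$. The part of $S$ over $U_n$ is bounded by the upper curve over $\gamma$, the arc $\alpha$, and their images under $\rho_Y$. Along $\alpha$ the outward conormal is $\partial_r$, and $\langle\chi,\partial_r\rangle=R\cos\phi$. The total flux is zero, so by $\rho_Y$-symmetry
\begin{equation}\label{balance}
\Flux(\gamma)+\int_\alpha R\cos\phi\,dl=0,
\end{equation}
where $dl$ is arclength. The first two integrals in \eqref{flux} can be evaluated on the diameter of $U_n$. This gives
\begin{equation}\label{half}
\Flux(\gamma)=-(2R^2+1)\sin a-\int_\gamma\omega-2\Im\int_\gamma u_\zeta^2\,k\,d\zeta+O(L^{-2}).
\end{equation}
In particular $\Flux(\gamma)=O(R^2)$. Since $dl\geq R|d\phi|$, equation \eqref{balance} gives $\int_\alpha|d\phi|=O(1)$. Integration by parts then gives $\int_\alpha\cos\phi\,du=O(1)$.

On $\alpha$ we have $dz=d\phi-du$. By the Cauchy--Schwarz inequality,
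$$dl=\sqrt{R^2d\phi^2+dz^2}\geq\frac{R^2d\phi+dz}{\sqrt{R^2+1}}=\sqrt{R^2+1}\,d\phi-\frac{du}{\sqrt{R^2+1}}.$$
Since $\alpha$ runs from $\phi=-a$ to $\phi=a$, we obtain
$$\int_\alpha R\cos\phi\,dl\geq(2R^2+1)\sin a-\int_\alpha\cos\phi\,du+O(R^{-2}).$$
Insert this and \eqref{half} in \eqref{balance}. \qed

\subsection{Proof of Proposition \ref{cross2}}
Let $N$ be the union of the disks of radius $\varepsilon$ about $o$ and about the escaping points. All the centers lie on $\phi=0$, so $N$ meets the equator exactly where $|\phi|<\varepsilon$. On the rest of the diameter of $U_n$ we have $\omega=\cos\phi\,du$.

Apply Stokes' theorem on $U_n\setminus N$. The components of $N$ that miss the equator contribute $O(\varepsilon)$, as in Section \ref{sec-cross}. Therefore
$$J=\int_{\gamma'}\omega+\int_{\alpha'}\cos\phi\,du+O(\varepsilon).$$
Here $\gamma'$ is the left half of the boundary of the component containing $o$, oriented from $o+i\varepsilon$ to $o-i\varepsilon$, and $\alpha'=\alpha\cap\{|\phi|\leq\varepsilon\}$.

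The upper curve over $\gamma'$ and the arc $\alpha'$ form a closed curve in $S$, so we may subtract $du$ from both integrands. On $\gamma'$ we have $k=1+O(\varepsilon)$, and hence $\int_{\gamma'}(\omega-du)=O(\varepsilon)$ by \eqref{est}. Finally,
$$\int_{\alpha'}(\cos\phi-1)\,du=O(\varepsilon^2)+\int_{\alpha'}u\sin\phi\,d\phi=O(\varepsilon),$$
because $\int_\alpha|d\phi|=O(1)$. \qed

\section{Proof of Theorem \ref{thm2}}\label{limit}

We may assume that $h_n\geq\eta>\pi/2$. By Theorem \ref{bound} and Proposition \ref{sheets}, there is an $r_1$ such that $M_n\cap\{r_1\leq r\leq\pi R_n/2\}$ consists of a multigraph
$$z=f_n=\theta-u_n,\qquad\theta\in\R,\qquad|u_n|\leq\pi,$$
of slope at most $1$, and its image under $\rho_Z$. Here $u_n$ has been extended by odd reflections.

\subsection{Smooth convergence}\label{smooth}
Fix $t\geq r_1$ and $z_0\in\R$, and let $w=e^{-|z-z_0|/(4t)}$. For large $n$, on $M_n\cap\{r\leq t\}$,
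$$\Div_{M_n}(w\lambda\partial_r)\geq w\frac{d\lambda}{dr}-\lambda|\nabla w|\geq\frac w4.$$
This part of $M_n$ has linear area growth, being periodic or asymptotic to $H$. So the divergence theorem applies and gives
$$\int_{M_n\cap\{r\leq t\}}w\leq4t\int_{M_n\cap\{r=t\}}w\,dl\leq C(t).$$
Thus area is locally uniformly bounded. So is genus, since a compact set meets a bounded number of copies of $S_n$. By the compactness theorem for embedded minimal surfaces with locally bounded area and genus \cite[Theorem 1.1]{W}, a subsequence converges to a properly embedded minimal surface $M\subset\R^3$. The convergence is smooth on each component of multiplicity one.

We may also assume that $f_n\to f=\theta-u$ smoothly for $r>r_1$. The sheets of $M_n$ over a point have heights $f_n(r,\theta+j\pi)$, $j\in\Z$. The difference $f_n(r,\theta+\pi)-f_n(r,\theta)$ never vanishes, by embeddedness, and is positive because $u_n$ is bounded. Its limit is nonnegative, and is not identically zero because $u$ is bounded. By the maximum principle it is positive. So the multiplicity is one in $\{r>r_1\}$.

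No complete, properly embedded minimal surface lies in a solid cylinder. Hence every component of $M$ meets $\{r>r_1\}$, and the convergence is smooth with multiplicity one everywhere. The two limit multigraphs are joined by $X$, so $M$ is connected.

\subsection{Conditions (A1) and (A2)}
At a point of $M\cap Y$, the tangent plane is $\rho_Y$-invariant. If it contained $Y$, the $\rho_Y$-invariant graphs $M_n$ over it would contain a segment of $Y$, which they do not. So $M$ meets $Y$ orthogonally. By Theorem \ref{bound} and smooth convergence, $M\cap Y$ consists of $O$ and exactly $g$ points on each side of $O$. In particular, $M$ is neither $H$ nor a plane.

The surface $M$ contains the lines listed in (A1). Near any other point of $M\cap H$ or $M\cap\{z=h\}$, the surfaces $M_n$ would be disjoint from $H$ or from $\{z=h_n\}$. Then $M$ would touch $H$ or $\{z=h\}$ from one side, contrary to the maximum principle. This proves (A1).

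The quotient $S/\rho_Y$ is connected, as in Proposition \ref{exist}. A simple closed curve in it that avoids $P$ is a limit of simple closed curves in $S_n/\rho_Y$, and these bound disks. For a fixed large $t$, the disks avoid the properly embedded arc $(S_n\cap\{r=t\})/\rho_Y$. By the maximum principle for $z$, their preimages then lie in a fixed compact set. So the original curve bounds a disk in $M/\rho_Y$. This disk misses the lines in (A1), which are unbounded and do not cross its boundary. Hence $S/\rho_Y$ is simply connected, and (A2) holds.

\subsection{Condition (A3)}
The description of the slices follows from (A1) and the convergence $f_n\to f$. It remains to show that $M/\sigma_{2h}$ is asymptotic to $H/\sigma_{2h}$.

Suppose $h<\infty$. By \eqref{schauder}, $\Delta u\to0$ as $s\to\infty$. Any limit of translates $u(\cdot+s_j)$, with $s_j\to\infty$, is a bounded harmonic function on the plane that vanishes on $\theta=0$. So $u$ and $Du$ tend to zero, as required.

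Suppose $h=\infty$. Then $M/\rho_Y$ consists of two disks glued along the arc $(X\cup Z)/\rho_Y$, so it is a plane. Its double cover $M$ has $2g+1$ branch points, hence finite genus and one end. By Bernstein and Breiner \cite[Corollary 1.3]{BB1}, a nonflat, complete, embedded minimal surface with finite genus and one end is $C^0$-asymptotic to some helicoid.

In our case the two multigraphs show that this helicoid has a vertical axis and the same signed pitch as $H$. Its axis is $Z$ by $\rho_Z$-symmetry, and it equals $H$ because $X\subset M$. So $u\to0$ at infinity. Interior estimates improve this to $C^1$ decay away from the axis. Near the axis, apply the argument of Section \ref{smooth} to $\sigma_{t_j}M$ with $|t_j|\to\infty$; the area bounds there are independent of $z_0$. It shows that $\sigma_{t_j}M\to H$ smoothly with multiplicity one. Thus $M$ is asymptotic to $H$. \qed

\appendix
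\section{Auxiliary results}

Throughout, $M$ is admissible of type $(g,h,R)$ with $h\geq\eta>\pi/2$.

\subsection{Area estimate and short loops}

\begin{proposition}\label{area}
Let $\Sigma\subset S$ be a compact region with piecewise smooth boundary. For all $\theta_0,z_0$ and all $t_1,t_2>0$,
$$\area\big(\Sigma\cap\{|\theta-\theta_0|<t_1,\ |z-z_0|<t_2\}\big)\leq\int_{\partial\Sigma}(t_1\lambda+t_2)\,dl.$$
\end{proposition}

\begin{proof}
Let $\psi_1(\theta)$ and $\psi_2(z)$ be the truncations of $\theta-\theta_0$ to $[-t_1,t_1]$ and of $z-z_0$ to $[-t_2,t_2]$. Let $n_\theta,n_z$ be the components of the unit normal along $\lambda^{-1}\partial_\theta$ and $\partial_z$. Since $\partial_\theta$ and $\partial_z$ are Killing fields,
$$\Div_S(\psi_1\partial_\theta+\psi_2\partial_z)=\psi_1'(1-n_\theta^2)+\psi_2'(1-n_z^2).$$
This is nonnegative, and it is at least $1$ on the set in question. Now integrate over $\Sigma$.
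\end{proof}

\begin{proposition}\label{loops}
There is an absolute constant $K$ with the following property. A loop $\gamma\subset S$ through $q$, of length less than $\ell\leq\dd(q)/K$, is contractible in the intrinsic ball of $S$ with center $q$ and radius $K\ell$.
\end{proposition}

\begin{proof}
We may assume that the image of $\gamma$ in the disk $S/\rho_Y$ is in general position. Add to this image the relatively compact components of its complement. The result is a compact, simply connected set $\Sigma'$. Its preimage $\Sigma\subset S$ has boundary in $\gamma\cup\rho_Y\gamma$.

Put $t=K\ell/2\leq\dd(q)/2$. Within distance $t$ of $q$ we have $\frac12\lambda(q)\leq\lambda\leq\frac32\lambda(q)$. Apply Proposition \ref{area} with $t_1=2t/\lambda(q)$ and $t_2=t$. It shows that the part of $\Sigma$ within distance $t$ of $q$ has area at most $8t\ell=16t^2/K$.

Suppose that some point of $\Sigma$ has intrinsic distance at least $t/4$ from $\gamma\cup\rho_Y\gamma$. By symmetry and the connectedness of $\Sigma'$, there is then an intrinsic ball of radius $t/4$ contained in $\Sigma$ whose center is at distance $t/4$ from $\gamma$. The mean curvature of $S$ in $\R^4$ is at most $2/R\leq1/t$. So by monotonicity this ball has area at least $ct^2$, with $c>0$ absolute. For large $K$ this is a contradiction.

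Hence $\Sigma$ lies in the union of the intrinsic balls of radius $t/2$ about $q$ and $\rho_Yq$. In particular it misses $P$, so the covering $\Sigma\to\Sigma'$ is unbranched, and therefore trivial. The component containing $\gamma$ is simply connected and lies within distance $3t/2$ of $q$.
\end{proof}

\subsection{Counting tangencies}

\begin{proposition}\label{rado}
The form $d\theta$ on $M$ extends analytically across the axes. Each of $d\theta$ and $dz$ has at most $4g$ zeros on $M/\sigma_{2h}$. If $h<\infty$, then
\begin{equation}\label{wedge}
\min\{0,\pi-h\}\leq\theta\leq\max\{\pi,h\}\quad\text{on }S.
\end{equation}
\end{proposition}

\begin{proof}
Near a point of an axis, choose conformal coordinates $(x,y)$ on $M$ in which $\rho_Z$ is $x\mapsto-x$. The analytic function $\lambda e^{i\theta}$ is odd in $x$, so it equals $xw$ with $w$ analytic. We have $w\neq0$ because $M$ is immersed. Thus $\theta=\arg w$ modulo $\pi$, which gives the extension.

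Let $q\in M$. The function $\lambda\sin(\theta-\theta(q))$ is a horizontal coordinate function of $\R^4$ (of $\R^3$ if $R=\infty$). It therefore solves an equation $\Delta_M\varphi+c\varphi=0$ with $c$ analytic. It is not identically zero, since $M$ contains $X$ and $P$. So its leading term at $q$ is a homogeneous harmonic polynomial. The leading term of $\theta-\theta(q)$ is a multiple of that polynomial or, on an axis, of its quotient by $x$. In either case it is a product of $m\geq1$ distinct real linear factors. Hence $\theta$ has no local extremum, and each zero of $d\theta$ is isolated and has index $1-m<0$. The same holds for the harmonic function $z$.

If $R<\infty$, the indices add up to $-4g$ by Proposition \ref{topology}. Suppose $R=\infty$. By (A3) and interior estimates (on disks of radius $r/2$ where $r$ is large), both forms are positive near infinity on the tangential part of $\partial_\theta+\partial_z$, as they are on $H$. So the sum of the indices is the Euler characteristic of $M/\sigma_{2h}$ minus that of $H/\sigma_{2h}$, which is $-2g$.

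Finally, $\theta$ has no local extremum in $S$. Being even across the axes, it has none on the vertical edges either. Inequality \eqref{wedge} holds on the horizontal edges and, if $R=\infty$, for large $r$. So it holds on $S$.
\end{proof}

\subsection{Curvature estimate}

We will use twice the following consequence of \eqref{edges} and $h\geq\eta$. If the values of $\theta$ on two horizontal edges differ by less than $\min\{\pi/2,2\eta-\pi\}$, then the two edges are
\begin{equation}\label{pairs}
X^-\text{ and }\Gamma^+,\qquad\text{or}\qquad X^+\text{ and }\Gamma^-.
\end{equation}

\begin{proposition}\label{curvature}
The second fundamental form of $\overline S$ satisfies $|A|\leq C/\dd$, with $C=C(g,\eta)$.
\end{proposition}

\begin{proof}
Suppose not. The usual point selection gives admissible surfaces $M_n$ and points $q_n\in\overline S_n$ with the following properties. The numbers $\mu_n=|A|(q_n)$ satisfy $\mu_n\dd(q_n)\to\infty$. After dilation by $\mu_n$, we have $|A|\leq2$ on intrinsic balls of $\overline S_n$ about $q_n$ whose radii tend to infinity. By reflection the same bound holds on intrinsic balls of $M_n$.

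Along a subsequence, the dilated pointed surfaces $(M_n,q_n)$ converge to a complete, connected, nonflat minimal immersion $\widehat\Sigma\to\R^3$. The $\overline S_n$ converge to a region $\Sigma\subset\widehat\Sigma$. Since $\mu_n\lambda(q_n)\to\infty$, the region $\Sigma$ is bounded by at most two parallel lines, and if there are two they come from a pair \eqref{pairs}. Reflection in these lines generates $\widehat\Sigma$ from $\Sigma$.

The immersion is injective. To see this, note that local sheets which meet must coincide, because the $M_n$ are embedded. If two points had the same image, $M_n$ would therefore give two nowhere equal normal graphs over larger and larger parts of the universal cover of $\widehat\Sigma$. Their normalized difference would converge to a positive Jacobi field. The cover would be stable, hence flat \cite{FS}.

By Proposition \ref{loops}, $\Sigma$ is simply connected. So is $\widehat\Sigma$, which consists of one copy of $\Sigma$, two copies, or an infinite chain of copies. A complete, embedded, simply connected minimal surface in $\R^3$ is a plane or a helicoid \cite{CM,MR}. Thus $\widehat\Sigma$ is a helicoid.

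Suppose $\Sigma$ has at most one boundary line. Then $\widehat\Sigma$ is a limit of at most two copies of $\overline S_n$. Suitably normalized, $\theta$ and $z$ converge to linear functions with orthogonal gradients. At least one of the gradients is not parallel to the axis of $\widehat\Sigma$. That function has infinitely many nondegenerate critical points on $\widehat\Sigma$. These persist on $M_n$, contrary to Proposition \ref{rado}.

Suppose $\Sigma$ has two boundary lines. It is then the part of a helicoid between two parallel rulings, so it contains lines in all directions perpendicular to the axis. Any half-space containing $\Sigma$ must have its boundary perpendicular to the axis. But by \eqref{pairs}, the bound $|z|\leq h_n$ puts $\Sigma$ in a half-space with horizontal boundary, and \eqref{wedge} puts it in one with vertical boundary. This is again a contradiction.
\end{proof}

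\subsection{Proof of Proposition \ref{sheets}}\label{app-sheets}
Call a point of $\overline S$ \emph{steep} if the tangent plane there is vertical or has slope greater than $1$.

\medskip
\emph{Step 1.} There is a constant $\Lambda_0$ such that, where $\dd\geq\Lambda_0$:
\begin{itemize}
\item the function $r$ has no critical point on $\overline S$;
\item every steep point lies on an arc of a slice $\overline S\cap\{r=t\}$ that has length less than $5$ and joins a pair of edges \eqref{pairs}.
\end{itemize}
To prove this, consider points $q_n\in\overline S_n$ with $\dd(q_n)\to\infty$. By Proposition \ref{curvature}, a subsequence of the pointed surfaces $(\overline S_n,q_n)$ converges, without dilation, to a plane, a half-plane or a flat strip. The boundary lines of the limit have the radial direction. The limit lies in a horizontal slab of height $\pi$, because $0\leq\theta-z\leq\pi$ and $|\nabla\theta|\to0$. A plane or half-plane is therefore horizontal. A strip comes from a pair \eqref{pairs}, and its width is at most $\pi\sqrt2<5$ if its slope is at least $1$. In every case the limit contains the radial direction. Both assertions follow.

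\medskip
\emph{Step 2.} Let $\beta=\frac12\min\{\pi/2,\eta-\pi/2\}$ and $\Lambda_1=(\Lambda_0+6)/\sin\beta$. Restrict $r$ to the interval $I=\{\lambda\geq\Lambda_1\}$. If $I$ is empty there is nothing to prove. We have $\dd\geq\Lambda_0$ wherever $|\theta-\pi/2|\geq\beta$. The sector $V=\{r\in I,\ |\theta-\pi/2|\leq\beta\}$ is at distance more than $5$ from the horizontal edges. By Step 1 there are no steep points over $V\cap\{\dd\geq\Lambda_0\}$, so $S$ is a finite covering of this set. Let $m$ be the number of sheets over the side $\theta=\pi/2+\beta$. By (A3), $m\geq1$.

Suppose $h<\infty$. For $t\in I$, consider the compact one-dimensional manifold
$$\overline S\cap\{r=t,\ \theta\geq\pi/2+\beta\}.$$
It has $m$ endpoints on $\theta=\pi/2+\beta$, one on $X^-$ and one on $\Gamma^+$. A component with a steep point joins $X^-$ to $\Gamma^+$. On any other component $\theta$ is strictly monotone, so that component is not closed and does not have both ends on $\theta=\pi/2+\beta$. Since $m\geq1$, the only possibility is that $m=2$ and that there are two components, without steep points, ending on $X^-$ and on $\Gamma^+$.

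The upper one ends on $\Gamma^+$. For $h\leq\pi$ this is because $\Gamma^+$ lies on the upper boundary $z=\theta$ of $H^+$. For $h\geq\pi$ it is because $X^-$ lies on the lower boundary $z=\theta-\pi$.

If $h=\infty$, there are no steep points where $\dd\geq\Lambda_0$. Then $S$ covers each of the sets $I\times[\pi/2+\beta,\pi)$ and $I\times(\pi,\infty)$. By (A3) there are two sheets and one sheet respectively, and again the lower sheet ends on $X^-$.

Every point of $V\cap\{\dd\geq\Lambda_0\}$ can be joined, within that set, to a side of $V$ by increasing $|\theta-\pi/2|$. So the covering over this set has two sheets, and ordering them by height gives two graphs. Together with $\rho_Y$-symmetry, this proves the description of $\overline S$ over $\{\dd\geq\Lambda_1\}$.

\medskip
\emph{Step 3.} Let $\Lambda=2\Lambda_1$ and suppose $\dd(q)\geq\Lambda$. After Schwarz reflection across $\theta=0$ and $\theta=h$, the function $f$ solves the minimal surface equation on the disk of radius $\dd(q)/2$ about $q$. It has slope at most $1$ and bounded oscillation there. The interior $C^{1,\alpha}$ and Schauder estimates give $|Df|\leq C\delta^{-1}$ and $|D^2f|\leq C\delta^{-2}$ at $q$. In the coordinate $\zeta$ the equation reads
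$$\Div(Df/W)=0,\qquad W=\sqrt{1+\lambda^{-2}|Df|^2}.$$
Hence
$$|\Delta u|=|\Delta f|\leq|Df|\,|DW|\leq\lambda^{-2}\big(|Df|^2|D^2f|+|Df|^3\big).$$
Since $\delta\leq1$, this gives \eqref{schauder}. \qed

\subsection{Flux}
The following formulas appear in \cite[Appendix A.3]{II}. We include the short computation.

\begin{proposition}\label{fluxformula}
Let $z=f$ be a minimal graph, and let $\gamma$ be a curve in its domain with right-hand euclidean unit normal $\nu$. The flux of $\partial_z$ across the curve over $\gamma$ is $\int_\gamma W^{-1}Df\cdot\nu\,|d\zeta|$. The flux of a horizontal Killing field $\chi=(\Re k,\Im k)$ is
$$\int_\gamma\lambda^2\chi\cdot\nu\,|d\zeta|-2\Im\int_\gamma f_\zeta^2\,k\,d\zeta+O\Big(\int_\gamma\lambda^{-2}|Df|^4|k|\,|d\zeta|\Big).$$
\end{proposition}

\begin{proof}
The inner products of the conormal with $\partial_z$ and with $\chi$, multiplied by the length element of the graph, are
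$$\frac{Df\cdot\nu}W\,|d\zeta|\qquad\text{and}\qquad\Big(\lambda^2W\,\chi\cdot\nu-\frac{(Df\cdot\chi)(Df\cdot\nu)}W\Big)|d\zeta|.$$
Expand $W$ in powers of $\lambda^{-2}|Df|^2$. Since $\nu\,|d\zeta|=-i\,d\zeta$, the quadratic term in the second expression is
$$\Big(\tfrac12|Df|^2\chi\cdot\nu-(Df\cdot\chi)(Df\cdot\nu)\Big)|d\zeta|=-2\Im(f_\zeta^2\,k\,d\zeta),$$
and the formula follows.
\end{proof}

\end{document}
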